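\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb,esint}
\usepackage{fullpage}

\providecommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\providecommand{\dx}{\, \mathrm{d} x}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\def\eps{\varepsilon}
\def\les{\lesssim}
\def\ges{\gtrsim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Singular sets of full dimension for minimizers of quasiconvex integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask how large the singular set of a minimizer of a strongly quasiconvex integral can be. If the integrand has bounded second derivatives, its Hausdorff dimension is known to be less than the dimension $n$ of the domain. We show that under the hypotheses of the partial regularity theorem of Acerbi and Fusco, and under the original hypotheses of Evans with $p>2$, it can be equal to $n$. On the other hand, for quadratic growth the singular set is always negligible for the gauges $r^n|\log r|^s$, $s<1$. The example is a branched microstructure whose phases cannot self-accommodate. The same construction gives two homogeneously incompatible sets of matrices which meet along a plane.
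\end{abstract}

\section{Introduction}
This note concerns the size of the singular set of minimizers of quasiconvex integrals. We show that the hypotheses of the classical partial regularity theorems imply no bound on its Hausdorff dimension. For integrands of quadratic growth, the classical conclusion (zero Lebesgue measure) can nevertheless be improved by a logarithm.

Let $\Omega\subset\R^n$, $n\ge2$, be bounded and open, and let $W:\R^{m\times n}\to\R$ be of class $C^2$. We say that $W$ is \emph{$\gamma$-quasiconvex} if
\begin{equation}\label{qc}
 \int_{\R^n} \big(W(A+\nabla\phi)-W(A)\big)\dx\ge\gamma\int_{\R^n}|\nabla\phi|^2\dx
\end{equation}
for every matrix $A$ and every Lipschitz map $\phi$ with compact support, and \emph{strongly quasiconvex} if this holds for some $\gamma>0$. We mostly deal with quadratic growth,
\begin{equation}\label{growth}
 |W(Y)|\les 1+|Y|^2.
\end{equation}
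A map $u\in H^1(\Omega,\R^m)$ is a minimizer if it minimizes $\int_\Omega W(\nabla u)\dx$ for its own boundary values. Its singular set $\Sing u$ is the set of points of $\Omega$ near which $u$ is not $C^1$.

Evans \cite{Ev} proved that $|\Sing u|=0$ if, for some $p\ge2$,
\begin{equation}\label{evans}
 |D^2W(Y)|\les 1+|Y|^{p-2},\qquad \int_{\R^n} \big(W(A+\nabla\phi)-W(A)\big)\dx\ges\int_{\R^n}|\nabla\phi|^2+|\nabla\phi|^p\dx
\end{equation}
(minimizers are then taken in $W^{1,p}$). Acerbi and Fusco \cite{AF} showed that no bound on $D^2W$ is needed. In particular, strong quasiconvexity and \eqref{growth} suffice. Whether $\dim_H\Sing u<n$ has been a long-standing question (see \cite{Min}). Kristensen and Mingione \cite{KrMi} proved this for Lipschitz minimizers. Recently De Filippis, Kristensen, Mingione and Strong \cite{DKMS} removed the Lipschitz assumption, under structure conditions on the integrand for which we refer to their paper. In our setting the dimension is below $n$ as soon as $D^2W$ is bounded (see also the end of Section~\ref{secup}). As for examples, Guerra and Tione \cite{GT} have found a minimizer in the plane with one singular point, which gives singular sets of dimension $n-2$. We answer the question in the generality of \cite{Ev} and \cite{AF}. Let $\mathcal H^{n,s}$ be the Hausdorff measure with gauge $r^n|\log r|^s$.

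\begin{theorem}\label{main}
Let $n\ge2$.
\begin{enumerate}
\item[(i)] If $W\in C^2(\R^{m\times n})$ is strongly quasiconvex and satisfies \eqref{growth}, then for every minimizer $u$,
\[\mathcal H^{n,s}(\Sing u)=0\qquad\textrm{for all } s\in(0,1).\]
\item[(ii)] Let $m\ge36$ and let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing and unbounded. There is a smooth, strongly quasiconvex $W$ which satisfies \eqref{growth} and $|D^2W(Y)|\les1+\omega(|Y|)$, and there is a minimizer $u$ on a cube, with $\nabla u\in BMO$, such that
\[\dim_H\Sing u=n.\]
\item[(iii)] For $m\ge 36$ and every $p>2$, such a minimizer also exists for a smooth integrand satisfying \eqref{evans}.
\end{enumerate}
\end{theorem}

By the results recalled above, (ii) becomes false if $\omega$ is bounded, or if $BMO$ is replaced by $L^\infty$. We do not know whether $s=1$ is the critical exponent in (i), since our example is not quantitative at this level. We have not tried to minimize the number $36$, and we have no example for small $m$, such as $m=n\in\{2,3\}$.\\

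The approach has parallels in the work of Bella and Goldman \cite{BG} on the nucleation of martensite. Their key observation is that a pattern of self-similar cells, refining as in Kohn and M\"uller \cite{KM}, can be used at a corner of a specimen even though it is not \emph{self-accommodating}, that is, even though it cannot be closed up in the bulk. They prove that this is optimal by covering the nucleus with balls, each of which has a definite cost. Our proof of (i) also involves a covering. For (ii) we turn a lack of self-accommodation into a source of quasiconvexity. We build a branching pattern whose gradients admit no self-accommodating mixture at all, and show that they therefore lie in the zero set of a nonnegative, strongly quasiconvex integrand. The cells refine towards a Cantor set. To reach dimension $n$ the cells must become thinner and thinner, and the second derivatives of the integrand must then blow up. We thus add a component whose gradient slowly drifts to infinity. It acts as a clock, which tells the integrand which generation of cells it is looking at.

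The construction also bears on the nucleation problem itself. Following Ball and James \cite{BJ}, two disjoint compact sets $K_\pm\subset\R^{m\times n}$ are \emph{incompatible} if every gradient Young measure on a connected domain which is supported in $K_+\cup K_-$ is supported in one of them. They are \emph{homogeneously incompatible} if this holds for homogeneous gradient Young measures. For $m=n=2$, Kirchheim and Sz\'ekelyhidi \cite{KS} proved that the two notions agree, and that the range of the gradient of a Lipschitz map has a connected rank-one convex (hence quasiconvex) hull. To our knowledge, it was not known whether this extends to higher dimensions. The closest result is that of Iwaniec, Verchota and Vogel \cite{IVV}: the polyconvex hulls of the gradients on the two sides of a plane need not be rank-one connected.

\begin{theorem}\label{flat}
Let $n\ge2$ and $m\ge32$. There are disjoint compact sets $K_\pm\subset\R^{m\times n}$ such that every homogeneous gradient Young measure supported in $K_+\cup K_-$ is a Dirac mass, and a Lipschitz map $u:\R^n\to\R^m$ with $\nabla u\in K_\pm$ in $\{\pm x_2>0\}$.
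\end{theorem}

In particular, $K_+\cup K_-$ is quasiconvex and disconnected. The two phases cannot be mixed in the bulk, and yet any corner cut off by the plane $\{x_2=0\}$ can be occupied by one of them, inside the other, at no elastic cost.

Several tools are borrowed. The combination of a Caccioppoli inequality with Dorronsoro's estimate \cite{Do} is from \cite{KrMi}. Certifying minimality through null Lagrangians goes back at least to \v Sver\'ak and Yan \cite{SY}, and the strategy of placing a well on the range of the gradient is that of \cite{GT}, where this range is a smooth torus. The use of Lipschitz truncation \cite{AF84} to lower the growth of a quasiconvex function is due to Zhang \cite{Zh}.\\

\textbf{Notation} We write $a\les b$ if $a\le Cb$ for a constant $C$ which does not depend on the running variables (points, matrices, test functions, scales). The average of $f$ over $B$ is $(f)_B$, and matrices carry the Euclidean norm. We identify $\R^2$ with $\CC$ and write the action of a $2\times2$ matrix as $Mz=M^+z+M^-\bar z$. Then $\det M=|M^+|^2-|M^-|^2$ and $|M|^2=2|M^+|^2+2|M^-|^2$, and for $M=\nabla f$ we have $M^+=\partial f$, $M^-=\bar\partial f$. For a function $F$ on matrices, $F_A(\xi):=F(A+\xi)-F(A)-DF(A)\xi$.

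\section{The model}\label{secmod}

We first recall two facts on a strongly quasiconvex $W\in C^2$ satisfying \eqref{growth}. Since $W$ is rank-one convex, we have (see \cite{Da})
\begin{equation}\label{lip}
 |W(Y)-W(Y')|\les(1+|Y|+|Y'|)\,|Y-Y'|.
\end{equation}
The second fact is the regularity criterion of \cite{AF}.

\begin{lemma}\label{epsreg}
For every $L>0$ there is $\eps>0$ such that the following holds. If $u$ is a minimizer, $B=B(x,r)\subset\Omega$, $|(\nabla u)_B|<L$ and $\fint_B|\nabla u-(\nabla u)_B|^2<\eps$, then $x\notin\Sing u$.
\end{lemma}

We now describe the energy wells of our examples. A \emph{color} is a pair $c=(e,i)\in\{0,1\}\times\{1,2,3\}$. We view a matrix $X\in\X:=\R^{34\times2}$ as a list of seventeen $2\times2$ blocks: $P_c$ and $R_c$ for each of the six colors, $H_{e,1}$ and $H_{e,2}$ for $e=0,1$, and a last block $N$. We put $H_e^\pm:=(H_{e,1}^\pm,H_{e,2}^\pm)\in\CC^2$. A compact set $K\subset\X$ is \emph{admissible} if there are smooth maps $G_0,G_1:\CC^2\to\X$ such that for every $X\in K$ and every color $c=(e,i)$,
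\begin{gather}
 \det P_c\ge0,\qquad |P_c|\,|R_c|=0,\qquad \sum_{c'}\tr R_{c'}>0,\label{K1}\\
 \det P_c<1\quad\Longrightarrow\quad H_e^-=0\ \textrm{ and }\ X=G_e(H_e^+).\label{K2}
\end{gather}
These conditions rule out self-accommodation in the following sense.

\begin{lemma}\label{dirac}
Let $\nu$ be a probability measure on an admissible set, with barycenter $\bar X$. If $\nu$ commutes with the minors, i.e. $\int q\,\mathrm d\nu=q(\bar X)$ for every $2\times2$ minor $q$, then $\nu$ is a Dirac mass.
\end{lemma}

\begin{proof}
Since $\sum_c\tr\bar R_c>0$, there is a color $c=(e,i)$ for which one of the rows of $\bar R_c$ is not zero. The minors formed by that row of $R_c$ and a row of $P_c$ vanish on $K$, hence at $\bar X$. Both rows of $\bar P_c$ are thus multiples of the same vector, and $\int\det P_c\,\mathrm d\nu=\det\bar P_c=0$. By \eqref{K1}, $\det P_c=0$ $\nu$-a.e., so that the conclusion of \eqref{K2} holds $\nu$-a.e. Therefore
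\[\int|H_e^+|^2\,\mathrm d\nu=\int(\det H_{e,1}+\det H_{e,2})\,\mathrm d\nu=\det\bar H_{e,1}+\det\bar H_{e,2}=|\bar H_e^+|^2.\]
It follows that $H_e^+$ is $\nu$-a.e. constant, and so is $X=G_e(H_e^+)$.
\end{proof}

\section{Upper bound}\label{secup}

Here we establish part (i) of Theorem~\ref{main}. For a cube $Q$ of side $\ell$, let $B_Q$ be the concentric ball of radius $2\sqrt n\,\ell$. It suffices to treat $\Sing u\cap Q_0$, where $Q_0$ is a cube with $2B_{Q_0}\subset\Omega$. In this section the constants may depend on $W$, $u$ and $Q_0$. Let $\mathcal D_k$ be the family of dyadic subcubes of $Q_0$ of generation $k$, let $\ell_k$ be their side, and set
\[E_k:=\sum_{Q\in\mathcal D_k}\int_{B_Q}|\nabla u-(\nabla u)_{B_Q}|^2\dx.\]
We will show that for every $i\ge1$ there is an integer $k_i\in[2^i,2^{i+1})$ with
\begin{equation}\label{budget}
 E_{k_i}\les2^{-i}.
\end{equation}

Let us first deduce (i) from this. For $Q\in\mathcal D_{k_{i+1}}$, let $Q^*\in\mathcal D_{k_i}$ be its ancestor, so that $B_Q\subset B_{Q^*}$. We let $\mathcal B_i$ be the family of those $Q\in\mathcal D_{k_{i+1}}$ for which
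\begin{equation}\label{cost}
 \int_{B_Q}|\nabla u-(\nabla u)_{B_{Q^*}}|^2\dx\ge i^{-4}|B_Q|.
\end{equation}
The balls $B_Q$ of one generation have bounded overlap. Summing \eqref{cost}, we thus get
\begin{equation}\label{badvolume}
 \sum_{Q\in\mathcal B_i}|Q|\les i^4E_{k_i}.
\end{equation}
For every $i_0$, the cubes of $\bigcup_{i\ge i_0}\mathcal B_i$ cover $\Sing u\cap Q_0$. Indeed, let $x\in Q_0$ lie in none of them, and let $Q_i\in\mathcal D_{k_i}$ be nested cubes containing $x$. Since \eqref{cost} fails and $\sum i^{-2}<\infty$, the averages $(\nabla u)_{B_{Q_i}}$ converge, and the mean square oscillation of $\nabla u$ on $B_{Q_i}$ tends to zero. The same then holds on the balls $B(x,\ell_{k_i})\subset B_{Q_i}$, and $x$ is regular by Lemma~\ref{epsreg}. Finally, the gauge of the diameter of $Q\in\mathcal B_i$ is at most $C2^{is}|Q|$. By \eqref{budget} and \eqref{badvolume}, the total for our covering is at most $C\sum_{i\ge i_0}i^42^{-i(1-s)}$, which tends to zero as $i_0\to\infty$. This gives (i).

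We are left with \eqref{budget}. It rests on a Caccioppoli inequality which does not involve $D^2W$.

\begin{lemma}\label{cacc}
Let $B_r\subset B_{2r}\subset\Omega$ be concentric balls, let $a$ be an affine map with gradient $A$, and let $\delta^2:=r^{-2}\fint_{B_{2r}}|u-a|^2$. Then
\[\fint_{B_r}|\nabla u-A|^2\dx\les\delta^2+(1+|A|)\,\delta.\]
\end{lemma}

\begin{proof}
We may assume that the center is $0$, that $r=1$ and that $\delta>0$. Let $w:=u-a$ and $I(t):=\int_{B_t}|\nabla w|^2$. Given $1\le t_1<t_2\le2$, put $d:=t_2-t_1$ and choose $\rho\in(t_1,t_2)$ such that $w\in H^1(\partial B_\rho)$ and
\[\int_{\partial B_\rho}|w|^2\les\frac{\delta^2}d,\qquad\int_{\partial B_\rho}|\nabla w|^2\les\frac{I(t_2)}d.\]
We extend this trace into a thin layer of $B_\rho$ by
\[\psi(x):=\Big(1-\frac{\rho-|x|}{\sigma}\Big)_+w\Big(\frac{\rho x}{|x|}\Big),\qquad\sigma:=\frac{\delta}{2(\delta+I(t_2)^{1/2})}\le\frac12.\]
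Then
\[\|\nabla\psi\|_{L^2}^2\les\frac1d\Big(\frac{\delta^2}\sigma+\sigma I(t_2)\Big)\les\frac{\delta\,(\delta+I(t_2)^{1/2})}d,\qquad\|\nabla\psi\|_{L^1}\les\sigma^{1/2}\|\nabla\psi\|_{L^2}\les\frac{\delta}{d^{1/2}}.\]
By \eqref{growth} and density, \eqref{qc} applies to $w-\psi\in H^1_0(B_\rho)$. Comparing also $u$ with $a+\psi$ and using \eqref{lip}, we find
\begin{align*}
 \gamma\int_{B_\rho}|\nabla w-\nabla\psi|^2&\le\int_{B_\rho}\big(W(\nabla u-\nabla\psi)-W(\nabla u)\big)+\int_{B_\rho}\big(W(A+\nabla\psi)-W(A)\big)\\
 &\les\int_{B_\rho}(1+|A|+|\nabla w|+|\nabla\psi|)\,|\nabla\psi|.
\end{align*}
With Young's inequality this yields $I(t_1)\le\frac12I(t_2)+Cd^{-2}(\delta^2+(1+|A|)\delta)$. The standard iteration lemma \cite[Lemma 6.1]{Gi} removes the first term on the right.
\end{proof}

Let $a_Q$ be the best affine approximation of $u$ in $L^2(2B_Q)$, and let
\[\delta_Q^2:=\ell_k^{-2}\fint_{2B_Q}|u-a_Q|^2\dx,\qquad D_k:=\sum_{Q\in\mathcal D_k}|Q|\,\delta_Q^2.\]
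By Poincar\'e's inequality, $|\nabla a_Q|^2+\delta_Q^2\les\fint_{2B_Q}|\nabla u|^2$. Lemma~\ref{cacc} and the Cauchy--Schwarz inequality thus give
\begin{equation}\label{ED}
 E_k\les\sum_{Q\in\mathcal D_k}|Q|\Big(1+\fint_{2B_Q}|\nabla u|^2\Big)^{1/2}\delta_Q\les D_k^{1/2}.
\end{equation}
In the other direction, we claim that
\begin{equation}\label{DE}
 \sum_{j\ge k+4}D_j\les E_k.
\end{equation}
To see this, fix $Q\in\mathcal D_k$. Subtract from $u$ the affine map with the same average and the same average gradient on $B_Q$, and multiply by a cut-off function. We obtain $f\in H^1(\R^n,\R^m)$ which differs from $u$ by an affine map on $\frac12B_Q$, with $\|\nabla f\|_{L^2}^2\les\int_{B_Q}|\nabla u-(\nabla u)_{B_Q}|^2$. If $j\ge k+4$ and $Q'\in\mathcal D_j$ is contained in $Q$, then $2B_{Q'}\subset\frac12B_Q$. We split $f=f_<+f_>$ in Fourier space at $|\xi|=1/\ell_j$ and apply the second order Poincar\'e inequality to $f_<$. This gives
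\[\sum_{Q'\subset Q}|Q'|\,\delta_{Q'}^2\les\ell_j^2\|\nabla^2f_<\|_{L^2}^2+\ell_j^{-2}\|f_>\|_{L^2}^2\les\int\min\Big\{\ell_j|\xi|,\frac1{\ell_j|\xi|}\Big\}^2|\xi|^2|\hat f|^2\,\mathrm d\xi.\]
The sum over $j$ of the right-hand side is at most $C\|\nabla f\|_{L^2}^2$, and \eqref{DE} follows by summing over $Q$.

Now let $\Sigma_k:=\sum_{j\ge k}E_j^2$. By \eqref{ED} and \eqref{DE}, $\Sigma_{k+4}\les E_k$. Hence $\Sigma_0<\infty$ and $\Sigma_k\ge\Sigma_{k+4}+c\,\Sigma_{k+4}^2$ for some $c>0$. As long as $\Sigma_{k+4}>0$, this implies
\[\frac1{\Sigma_{k+4}}-\frac1{\Sigma_k}\ge\frac c{1+c\,\Sigma_0},\]
so that $\Sigma_k\les1/k$. The smallest of the numbers $E_k^2$ with $2^i\le k<2^{i+1}$ is therefore at most $2^{-i}\Sigma_{2^i}\les4^{-i}$, which is \eqref{budget}.

Notice that if $D^2W$ is bounded, the Caccioppoli inequality of \cite{Ev} holds without the term linear in $\delta$. Then $E_k\les D_k$, and \eqref{DE} forces $E_k$ to decay geometrically. The covering above, with $k_i=i$, then gives $\dim_H\Sing u<n$, in agreement with \cite{DKMS}.

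\section{Lower bound}\label{seclow}

We turn to parts (ii) and (iii) of Theorem~\ref{main}, which follow from two lemmas. The first one provides an integrand for each admissible set. It is essential that neither its quasiconvexity constant nor its leading term at infinity depends on the set.

\begin{lemma}\label{integrand}
For every admissible $K$ there is a smooth $\beta:\X\to\R$, constant outside a compact set, such that $|X|^2+\beta(X)$ is nonnegative, vanishes on $K$ and is $\frac12$-quasiconvex.
\end{lemma}

The second one provides the branching pattern. A \emph{schedule} is a sequence $(j(k))_{k\ge0}$ with $j(0)=1$ and $j(k+1)-j(k)\in\{0,1\}$. It prescribes the shape of the cells of generation $k$.

\begin{lemma}\label{pattern}
There are numbers $\alpha_j\in(0,1]$ and admissible sets $K_J$, for $j,J\ge1$, with the following property. For every unbounded schedule there are a square $\Omega\subset\R^2$, a compact null set $S\subset\Omega$ with $\dim_HS=2$, and a map $u=(u',g)\in H^1(\Omega,\R^{34}\times\CC)$, smooth outside $S$, such that:
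\begin{enumerate}
\item $u'$ is Lipschitz, $\nabla g\in BMO$, and $\bar\partial g=N^+$, where $N$ is the last block of $\nabla u'$;
\item every $x\in\Omega\setminus S$ has a generation $k=k(x)\ge3$, which tends to infinity as $x$ approaches $S$, and $|\partial g(x)-\tau_k|\le1$, where $\tau_k:=\sum_{l<k}\alpha_{j(l)}$;
\item if $k=k(x)$ satisfies $J\le j(k-2)$ and $j(k+3)\le J+1$, then $\nabla u'(x)\in K_J$.
\end{enumerate}
\end{lemma}

We first explain how the theorem follows, starting with $n=2$ and $m=36$. We may assume that $\omega(t)\le t$. Let $\beta_J$ be given by Lemma~\ref{integrand} for $K_J$, and let $\Lambda_J$ be a nondecreasing sequence with $|\beta_J|+|D\beta_J|+|D^2\beta_J|\le\Lambda_J$. For a small universal $\eps>0$, choose numbers $T_J\ge10$, $J\ge2$, such that
\[T_{J+1}\ge10\,T_J,\qquad T_J\ge\Lambda_J/\eps,\qquad\omega(T_J)\ge\Lambda_J,\]
and put $T_1:=-\infty$. With a smooth $\eta:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, we let
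\[\beta(X,\tau):=\beta_1(X)+\sum_{J\ge2}\eta(\tau/T_J)\big(\beta_J(X)-\beta_{J-1}(X)\big).\]
For fixed $\tau$, this is a convex combination of those $\beta_J$ for which $T_J<\tau<2T_{J+1}$. Since the intervals $[T_J,2T_J]$ are disjoint,
\begin{equation}\label{slow}
 |\beta|+|D_X^2\beta|\le\Lambda_1+\omega(|\tau|),\qquad|\partial_\tau D_X\beta|+|\partial_\tau^2\beta|\le C\eps,
\end{equation}
with $C$ universal. For $Y=(X,M)\in\X\times\R^{2\times2}$ we define
\begin{equation}\label{defW}
 W(Y):=|X|^2+\beta(X,\re M^+)+|M^--N^+|^2.
\end{equation}
This function is smooth and nonnegative. By \eqref{slow} it satisfies \eqref{growth} and the required bound on $D^2W$.

Let us check \eqref{qc}. Write $\phi=(\phi',\phi'')$ with values in $\R^{34}\times\CC$, and let $\phi_N$ be the last two components of $\phi'$. By \eqref{slow},
\[|\beta(X+\xi,\tau+\sigma)-\beta(X+\xi,\tau)-\partial_\tau\beta(X,\tau)\,\sigma|\le C\eps(|\xi|^2+\sigma^2).\]
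Terms linear in $\nabla\phi$ integrate to zero, and $|\cdot|^2+\beta(\cdot,\tau)$ is $\frac12$-quasiconvex for each $\tau$. Hence
\[\int\big(W(A+\nabla\phi)-W(A)\big)\ge\frac12\int|\nabla\phi'|^2+\int|\bar\partial\phi''-\partial\phi_N|^2-C\eps\int|\nabla\phi|^2.\]
Since $\int|\nabla\phi''|^2=4\int|\bar\partial\phi''|^2\le8\int|\bar\partial\phi''-\partial\phi_N|^2+4\int|\nabla\phi'|^2$, the first two terms add up to at least $\frac1{10}\int|\nabla\phi|^2$. For small $\eps$, $W$ is thus $\frac1{20}$-quasiconvex.

Only now do we choose the schedule. Starting from $\tau_0=0$, we set recursively
\[j(k):=\max\{J:\tau_k\ge T_J/2\},\qquad\tau_{k+1}:=\tau_k+\alpha_{j(k)}.\]
Since $\alpha_j\le1$, this is a schedule. If it were bounded, the increments of $\tau_k$ would be bounded from below, which is absurd. So $j(k)\to\infty$ and $\tau_k\to\infty$. Let $u$ be given by Lemma~\ref{pattern}, let $x\in\Omega\setminus S$ have generation $k$, and suppose that $T_J<\re\partial g(x)<2T_{J+1}$. By the second property,
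\[\tau_{k-2}\ge T_J-3\ge T_J/2\qquad\textrm{and}\qquad\tau_{k+3}\le2T_{J+1}+4<T_{J+2}/2.\]
The third property then gives $\nabla u'(x)\in K_J$. Together with $\bar\partial g=N^+$, this shows that $W(\nabla u)=0$ in $\Omega\setminus S$, so that $u$ is a minimizer. As $\partial g$ is unbounded near every point of $S$, we have $\Sing u=S$.

For general $n\ge2$ and $m\ge36$, we apply \eqref{defW} to the upper left $36\times2$ block of $Y$ and add the squares of all other entries. By Fubini's theorem \eqref{qc} is preserved. We extend $u$ by zero components and independently of $x_3,\dots,x_n$. Its singular set is the product of $S$ with an $(n-2)$-dimensional cube, and (ii) is proven.

For (iii) we take $\omega(t)=t^{p-2}$. Let $\Pi Y$ be the vector made of $X$, of $M^--N^+$, and of the entries of $Y$ outside the upper left block. Then $\Pi\nabla u$ is bounded. Moreover $\|\nabla\phi\|_{L^p}\les\|\Pi\nabla\phi\|_{L^p}$ for compactly supported $\phi$, by the $L^p$ bound for the Beurling transform $\bar\partial f\mapsto\partial f$ (see \cite{AIM}) on each plane. Let $\Psi\ge0$ be smooth, convex and radial, zero on a ball containing the range of $\Pi\nabla u$, and equal to $|\cdot|^p$ plus a constant outside a compact set. For every $\delta>0$ the Hessian of $\Psi+\delta|\cdot|^2$ is at least $c_\delta|\cdot|^{p-2}$, so that $\Psi_A(\xi)\ge c_\delta'|\xi|^p-\delta|\xi|^2$ with $c_\delta'>0$. Taking $\delta$ small, we see that $W+\Psi\circ\Pi$ satisfies \eqref{evans}. It is nonnegative and vanishes on $\nabla u$, which proves (iii).

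\begin{proof}[Proof of Lemma~\ref{pattern}]
\emph{The cells.} Let $Q:=(-1,1)^2$ and let $z_1,\dots,z_4$ be the points $(\pm1\pm\ii)/2$. For $j\ge1$ we put
\[\lambda_j:=\frac12-\frac1{j+9},\qquad r_j:=\frac1{25(j+9)},\qquad Z^j:=\overline Q\setminus\bigcup_{l=1}^4(z_l+\lambda_jQ).\]
The four holes of the basic cell $Z^j$ are at distance $25r_j$ from $\partial Q$ and at least $50r_j$ from each other. Let $\hat Z^j$ be the open $3r_j$-neighborhood of $Z^j$. We equip $Z^j$ with the following objects.
\begin{itemize}
\item \emph{Discs.} The triangular lattice of spacing $2r_j/\sqrt3$ is the union of three translates of a lattice of spacing $2r_j$, and every point of the plane is within $2r_j/3$ of it. We keep the open discs of radius $r_j$, centered at lattice points, which meet $Z^j$. They form three classes $i=1,2,3$, each made of disjoint discs.
\item \emph{Cut-off functions.} We take $\chi_j\in C_c^\infty(\hat Z^j)$ equal to one on these discs. We also take $\zeta_j\in C_c^\infty(Q,[0,1])$ equal to one near the closed holes, with $y\cdot\nabla\zeta_j(y)\le0$.
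\item \emph{A vector field.} We take a smooth $v^j:Z^j\to\R^2$ with $\Div v^j=2$, equal to $y$ near $\partial Q$ and to $y-z_l$ near the $l$-th hole. To find it, start from any smooth field $v_0$ with this behavior near the boundary. By the divergence theorem $2-\Div v_0$ has zero integral. It has compact support in the interior of $Z^j$, which is connected, so it is the divergence of a smooth field with compact support there. We add this field to $v_0$.
\end{itemize}

Now fix a schedule. For words $w=w_1\dots w_k$ in the letters $1,\dots,4$, we define scales and centers by $\ell_0:=1$, $a_\emptyset:=0$ and
\[\ell_{k+1}:=\lambda_{j(k)}\ell_k,\qquad a_{wl}:=a_w+\ell_kz_l.\]
We call $wl$ a child of $w$. Whenever a word $w$ is under consideration, we write $k:=|w|$, $j:=j(k)$ and $y:=(x-a_w)/\ell_k$. Let $Q_w$, $Z_w$, $\hat Z_w$ be the sets of those $x$ for which $y$ belongs to $Q$, $Z^j$, $\hat Z^j$ respectively. The discs are transported in the same way. They have radius $\rho_k:=r_j\ell_k$, and a disc of class $i$ gets the color $(k\bmod2,i)$. The cells $Z_w$ tile $\overline Q\setminus S_0$, where
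\[S_0:=\bigcap_k\bigcup_{|w|=k}Q_w.\]

We have $\rho_k/3\le\rho_{k+1}\le\rho_k/2$. It follows that
\begin{equation}\label{neighbors}
 \textrm{if $w\neq w'$ and $\hat Z_w\cap\hat Z_{w'}\neq\emptyset$, then one of $w,w'$ is a child of the other.}
\end{equation}
Indeed, $\hat Z_w$ enters $Q_{wl}$ by at most $9\rho_{k+1}$, whereas the enlarged cells of the proper descendants of $wl$ stay at distance $23\rho_{k+1}$ from $\partial Q_{wl}$. Descendants of two different children of $w$ are separated by a gap of width $50\rho_k$. In particular, discs of the same color are disjoint.

The set $S_0$ is a product $S_1\times S_1$, with $|S_1|=2\prod_k2\lambda_{j(k)}=0$ because $j(k)\le k+1$. If the schedule is unbounded, then $\ell_k^{1/k}\to1/2$. The measure giving mass $4^{-k}$ to each $Q_w$ then gives mass at most $C4^{-k}\le C_dr^d$ to a disc of radius $r\in(\ell_{k+1},\ell_k]$, for every $d<2$. Thus $\dim_HS_0=2$.

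\medskip
\emph{The map.} We define $u'=((\Phi_c)_c,(v_c)_c,h_0,h_1,g_0)$ on $Q\setminus S_0$. The gradients of these components are the blocks $P_c$, $R_c$, $(H_{e,1},H_{e,2})$ and $N$. The amplitudes $\alpha_j$ will be fixed below, with $\alpha_{j+1}\le\alpha_j/10$.

Let $\varrho$ be smooth and nondecreasing, with $\varrho=0$ on $[0,3/4]$ and $\varrho=1$ on $[7/8,\infty)$. In each disc $B(b,\rho)$ of color $c$ we let
\begin{equation}\label{defPhi}
 \Phi_c(x):=b+\varrho\big(|x-b|/\rho\big)(x-b),
\end{equation}
and elsewhere $\Phi_c(x):=x$. Then $\det\nabla\Phi_c\ge0$, and $\det\nabla\Phi_c=1$ outside the discs of color $c$.

On $Z_w$, with $j':=j(k+1)$, we let
\[v:=\ell_k\Big(\alpha_{j'}v^j(y)+(\alpha_j-\alpha_{j'})(1-\zeta_j(y))\,y\Big).\]
For $w\neq\emptyset$ this field equals $\alpha_j(x-a_w)$ near $\partial Q_w$, on both sides. It is therefore smooth in $Q\setminus S_0$, and $\Div v\ge2\alpha_{j'}$ on $Z_w$. Let $\vartheta\ge0$ be smooth, with $\vartheta=1$ on $[0,2/3]$ and $\vartheta=0$ on $[3/4,\infty)$. Let $\vartheta_c(x)$ be the sum of $\vartheta(|x-b|/\rho)$ over the discs $B(b,\rho)$ of color $c$. Then $\sum_c\vartheta_c\ge1$, and we set
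\begin{equation}\label{defv}
 v_c:=\frac{\vartheta_c}{\sum_{c'}\vartheta_{c'}}\,v.
\end{equation}
By construction $\sum_cv_c=v$ and $|\nabla\Phi_c|\,|\nabla v_c|=0$.

Next we give each cell a label, which records its ancestry and the future of the schedule. With $\pi_k:=j(k)\bmod2$, let
\[t_w:=\sum_{l=0}^{k-1}10^{-l}(w_{k-l}+4\pi_{k-l})+\ii\sum_{l=1}^\infty10^{-l}\pi_{k+l}.\]
Then $|t_w|\le10$, $1\le\re t_w\le9$ if $k\ge1$, and
\begin{equation}\label{labels}
 \re t_{wl}=l+4\pi_{k+1}+\tfrac1{10}\re t_w,\qquad\im t_{wl}=10\im t_w-\pi_{k+1}.
\end{equation}
For $e=0,1$ we define
\[h_e:=\sum_{|w|\equiv e\ (\mathrm{mod}\ 2)}\alpha_j\,\ell_k\,\chi_j(y)\,\big(y^2/2,\ t_w\,y\big)\in\CC^2.\]
By \eqref{neighbors} the terms have disjoint supports. In the discs of a word $w$ of parity $e$ we therefore have
\begin{equation}\label{decode}
 \bar\partial h_e=0,\qquad\partial h_e=\alpha_j\,(y,t_w).
\end{equation}

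Finally, we build the clock. With $\Theta_w:=\alpha_j\ell_k^2\,\zeta_j(y)\,y^2/2$, we let
\[g_0:=\sum_w\bar\partial\Theta_w,\qquad g:=\sum_w\partial\Theta_w.\]
These sums are locally finite outside $S_0$, and $\bar\partial g=\partial g_0$. Near the squares $\overline Q_{wl}$ we have $\bar\partial\Theta_w=0$ and $\partial^2\Theta_w=\alpha_j$. Thus, on $Z_w$,
\[g_0=\bar\partial\Theta_w\qquad\textrm{and}\qquad\partial g=\tau_k+\partial^2\Theta_w.\]

The gradient of $v_c$ on $Z_w$, the gradient of the term of $h_e$ indexed by $w$, and $\nabla^2\Theta_w$ are all bounded by $C_j\alpha_j$, where $C_j$ depends only on $j$. We fix $\alpha_j\le\min\{1,1/C_j\}$, independently of the schedule. Then $|\nabla u'|\le C$ with $C$ universal, and $|\partial g-\tau_k|\le1$ on $Z_w$. Since almost every line parallel to an axis misses $S_0$, the map $u'$ extends to a Lipschitz map on $Q$. The partial sums of $g$ belong to $C_c^\infty(Q)$ and their $\bar\partial$-derivatives are uniformly bounded. The Beurling transform is bounded on $L^2$ and from $L^\infty$ to $BMO$, so $g\in H^1$ and $\nabla g\in BMO$.

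We take for $\Omega$ one of the squares of generation three, we put $S:=S_0\cap\Omega$, and we let $k(x)$ be the generation of a cell containing $x$. Since $S_0$ is a finite union of translates of $S$, we have $\dim_HS=2$ for unbounded schedules. The first two properties are proven.

\medskip
\emph{The wells.} Let $K_J$ be the closure of the set of all matrices $\nabla u'(x)$, where we range over \emph{all} schedules and over all points $x$ in a cell whose generation $k'\ge3$ satisfies $J\le j(k'-2)$ and $j(k'+3)\le J+1$. This set is compact, it does not depend on any schedule, and the third property holds by definition. Condition \eqref{K1} holds because $\sum_c\tr\nabla v_c\ge2\alpha_{J+1}$ at these points.

It remains to prove \eqref{K2}. Its hypothesis is open and its conclusion is closed, so it is enough to consider $X=\nabla u'(x)$ with $x$ as above. If $\det\nabla\Phi_c(x)<1$ for $c=(e,i)$, then $x$ lies in a disc of a word $w$ of parity $e$, and \eqref{decode} holds. By \eqref{neighbors}, $|k-k'|\le1$. Hence $k\ge2$, and the \emph{type}
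\[\mathsf T:=\big(w_k,\,j(k-1),\,j(k),\,j(k+1),\,j(k+2)\big)\]
belongs to the finite set $\{1,\dots,4\}\times\{J,J+1\}^4$. Only $w$, its parent and its children contribute to $u'$ in $\hat Z_w$. The type fixes their shapes, amplitudes and relative positions. By \eqref{labels}, it also makes their labels real affine functions of $t_w$. Consequently
\[\nabla u'=\Gamma_{e,\mathsf T}(y,t_w)\qquad\textrm{in }\hat Z_w,\]
where $\Gamma_{e,\mathsf T}$ is smooth on $\hat Z^j\times\CC$ and depends only on $e$ and $\mathsf T$.

The values of $\alpha_jt_w$ for different types are at a positive distance from each other. If the values of $j$ differ, this follows from $1\le\re t_w\le9$ and $\alpha_{J+1}\le\alpha_J/10$. Otherwise the labels differ in one of the first two digits of their real or imaginary part. Since all digits are at most $8$, they then differ by at least $1/900$. Moreover, in the discs $y$ stays in a compact subset of $\hat Z^j$. We can thus glue the finitely many maps $z\mapsto\Gamma_{e,\mathsf T}(z/\alpha_j)$, with cut-off functions, into one smooth map $G_e:\CC^2\to\X$ such that $\nabla u'(x)=G_e(\partial h_e(x))$ at all the points considered. This is \eqref{K2}.
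\end{proof}

\begin{proof}[Proof of Lemma~\ref{integrand}]
\emph{A well on $K$.} Let $f_0\ge0$ be a smooth function with zero set $K$. By \eqref{K1} and \eqref{K2},
\[f_0+\sum_{c=(e,i)}|R_c|^2\Big(|P_c|^2+|H_e^-|^2+|X-G_e(H_e^+)|^2\Big)\]
also has zero set $K$. Modifying it outside a large ball, we get a smooth $f\ge0$ with zero set $K$ which equals $|X|^2$ outside a compact set.

Fix $X_0\in K$ and a color $c=(e,i)$ with $R_c\neq0$ at $X_0$. At $X_0$ we then have $P_c=0$, and the conclusion of \eqref{K2} holds. Consider the combination of minors $q:=\det H_{e,1}+\det H_{e,2}+\Lambda\det P_c$, where $\Lambda>\max_K|H_e^-|^2$. Writing $z$ for the value of $H_e^+$ at $X-X_0$, and evaluating the other blocks at $X$, we have
\[q(X-X_0)=|z|^2-|H_e^-|^2+\Lambda\det P_c.\]
This is positive for $X\in K\setminus\{X_0\}$, by \eqref{K2} if $\det P_c<1$ and by the choice of $\Lambda$ otherwise. In an open neighborhood of $X_0$, the definition of $f$ gives
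\[|X-X_0|^2\les f(X)+|z|^2\qquad\textrm{and}\qquad|z|^2\le q(X-X_0)+Cf(X).\]
Outside this neighborhood, the closed set $\{q(\cdot-X_0)\le0\}$ misses $K$, so that $f\ges1+|X|^2$ on it. For small $\delta>0$, the function $\tilde f:=f+\delta q(\cdot-X_0)$ therefore satisfies $\tilde f\ge2\kappa|\cdot-X_0|^2$ on $\X$, for some $\kappa>0$. If $A$ is close enough to $X_0$, this implies
\begin{equation}\label{touch}
 \tilde f_A(\xi)\ge\kappa|\xi|^2\qquad\textrm{for all }\xi\in\X.
\end{equation}
Indeed, $D^2\tilde f\ge2\kappa$ in a ball around $X_0$, which settles the case when $A+\xi$ is in this ball. The other case follows from the lower bound on $\tilde f$, since $\tilde f(A)$ and $D\tilde f(A)$ tend to zero as $A\to X_0$.

By \eqref{touch} and the compactness of $K$, there is an open set $U\supset K$ with the following property. For all small $\eps$, the function $f-\eps|\cdot|^2$ is touched from below, at every point of $U$, by an affine function of $X$ and its minors.

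\medskip
\emph{A strongly quasiconvex integrand.} Let $F^\eps:=(f-\eps|\cdot|^2)^{pc}+\eps|\cdot|^2$, where $pc$ denotes the polyconvex envelope. This function is continuous and $\eps$-quasiconvex, and we have just seen that $F^\eps=f$ on $U$. Also $F^\eps=|X|^2$ outside a closed ball $B\supset K$ independent of $\eps\le1/2$, because the tangent planes of $f-\eps|\cdot|^2$ at distant points lie below its graph.

Recall that $f^{pc}(A)$ is the infimum of $\int f\,\mathrm d\nu$ over the finitely supported probability measures with barycenter $A$ which commute with the minors \cite[Chapter 6]{Da}. Suppose that $f^{pc}(A)=0$. Since $f=|X|^2$ at infinity, a minimizing sequence has a subsequence converging, together with its moments of order at most two, to a measure on $K$. By Lemma~\ref{dirac}, $A\in K$. Thus $f^{pc}$ has a positive minimum on $B\setminus U$. From $f-\eps|\cdot|^2\ge\frac12f-C\eps$ we get $F^\eps\ge\frac12f^{pc}-C\eps$, and we can fix $\eps>0$ such that $F^\eps\ge0$ on $\X$.

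Let $F^{\eps,\sigma}$ be a radial mollification of $F^\eps$ at scale $\sigma$. It is again nonnegative and $\eps$-quasiconvex. Take $\zeta\in C_c^\infty(\X\setminus K,[0,1])$ equal to one near $B\setminus U$, and consider
\[F^{\eps,\sigma}+(1-\zeta)(F^\eps-F^{\eps,\sigma}).\]
This function is smooth, nonnegative, zero on $K$, and equal to $|X|^2$ outside a compact set. The Hessian of its second term tends to zero uniformly as $\sigma\to0$, so it is $\eps/2$-quasiconvex for small $\sigma$. Multiplying by a constant, we obtain a nonnegative $1$-quasiconvex function which vanishes on $K$ and has the form
\[\Lambda'|X|^2+b(X),\qquad\Lambda'\ge1,\quad b\in C_c^\infty(\X).\]

\medskip
\emph{Lowering the growth.} Let $F:=(\Lambda'-\frac12)|\cdot|^2+b$, which is $\frac12$-quasiconvex. For large $L$, let $\psi\ge0$ be smooth, radial and convex, equal to $(\Lambda'-\frac12)|X|^2$ for $|X|\le L$, and equal to $\frac12|X|^2$ plus a constant outside a compact set. We claim that $V:=\psi+b$ is quasiconvex if $L$ is large enough. This will prove the lemma, with $|X|^2+\beta:=\frac12|X|^2+V$. We have to show that $\int V_A(\nabla\phi)\ge0$. Below, the constants and the radii $r_0,r_1,r_2$ do not depend on $L$.

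Let $K$ and the support of $b$ lie in $\{|X|<r_0\}$, and choose $r_1>r_0$ with $\frac12(r_1-r_0)^2\ge\max|b|$. We take $L\ge2r_1$. If $|A|\ge r_1$, then $V_A(\xi)=\psi_A(\xi)+b(A+\xi)\ge0$ for all $\xi$. Indeed, if $|A+\xi|<r_0$, then $D^2\psi\ge1$ on a final piece of length $r_1-r_0$ of the segment from $A$ to $A+\xi$, so that $\psi_A(\xi)\ge\frac12(r_1-r_0)^2$.

Now let $|A|\le r_1$ and put $\mu(\xi):=\min\{|\xi|^2,L|\xi|\}$. For $|\xi|\le L/2$ we have $V_A(\xi)=F_A(\xi)$, and $|F_A(\xi)|\les|\xi|^2$. By convexity $\psi_A\ge\mu/4$, while $|b_A(\xi)|\les1+|\xi|$. Hence there is $r_2$ such that, for large $L$, $V_A(\xi)\ge\mu(\xi)/8$ whenever $|\xi|\ge r_2$.

For $\lambda>0$, let $\phi_\lambda$ be a Lipschitz extension of $\phi$ from the set where the maximal function of $|\nabla\phi|$ is at most $2\lambda$ (see \cite{AF84}). It has compact support, $|\nabla\phi_\lambda|\le C_0\lambda$, and $O_\lambda:=\{\nabla\phi_\lambda\neq\nabla\phi\}$ satisfies
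\[|O_\lambda|\le\frac{C_0}\lambda\int_{\{|\nabla\phi|>\lambda\}}|\nabla\phi|.\]
Let $r_2\le\lambda\le L/(2C_0)$. Outside $O_\lambda$ we have $V_A(\nabla\phi)=F_A(\nabla\phi_\lambda)$. On $O_\lambda$ we have $V_A(\nabla\phi)\ge\frac18\mu(\nabla\phi)-C\lambda^2$ and $|F_A(\nabla\phi_\lambda)|\le C\lambda^2$. Applying \eqref{qc} to $F$ and $\phi_\lambda$, we find
\begin{align*}
 \int V_A(\nabla\phi)&\ge\frac12\int|\nabla\phi_\lambda|^2+\frac18\int_{O_\lambda}\mu(\nabla\phi)-C\lambda^2|O_\lambda|\\
 &\ge\frac18\int\mu(\nabla\phi)-C\lambda\int_{\{|\nabla\phi|>\lambda\}}|\nabla\phi|.
\end{align*}
We finally average over $\lambda$ with respect to $\mathrm d\lambda/\lambda$ and obtain
\[\int V_A(\nabla\phi)\ge\Big(\frac18-\frac C{\log(L/(2C_0r_2))}\Big)\int\mu(\nabla\phi),\]
which is nonnegative for large $L$.
\end{proof}

\section{Flat interfaces}\label{secflat}

We conclude with Theorem~\ref{flat}. Adding zero rows and columns, we may assume that $n=2$ and $m=32$, and we regard $\R^{32\times2}$ as the subspace $\{N=0\}$ of $\X$. Homogeneous gradient Young measures commute with the minors. By Lemma~\ref{dirac}, it is thus enough to find a Lipschitz map $u$ for which the closures $K_\pm$ of $\nabla u(\{\pm x_2>0\})$ are disjoint and have an admissible union.

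This time the cells refine towards a line. Let $\lambda$ be the golden ratio, so that $\lambda^2=\lambda+1$ and $\lambda^{-1}=\lambda-1$. For $k\in\mathbb Z$ we use the coordinate $y:=\lambda^kx$, and we let
\[Z_k:=\{1\le|y_2|\le\lambda\},\qquad\hat Z_k:=\{1-\tfrac1{20}<|y_2|<\lambda+\tfrac1{20}\}.\]
The sets $Z_k$ tile $\{x_2\neq0\}$, and $\hat Z_k$ meets $\hat Z_{k'}$ only if $|k-k'|\le1$. We cover $Z_k$ by colored discs as in Section~\ref{seclow}, using in the variable $y$ the triangular lattice generated by $1/60$ and $\exp(\ii\pi/3)/60$. Each of the three classes of discs is invariant under $y\mapsto y+1$. Let $\chi(y_2)$ be a cut-off function supported in $\hat Z_k$ and equal to one on the discs. We define $\Phi_c$ and $v_c$ by \eqref{defPhi} and \eqref{defv}, with $v(x):=(0,x_2)$, and we put
\[h_e:=\sum_{k\equiv e\ (\mathrm{mod}\ 2)}\lambda^{-k}\chi(y_2)\big(\exp(2\pi\ii y),\ \exp(2\pi\ii\lambda y)\big),\qquad u:=((\Phi_c)_c,(v_c)_c,h_0,h_1).\]

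The contribution of generation $k$ to $\nabla u$ depends on $y_1$ only through $(y_1,\lambda y_1)$ modulo $\mathbb Z^2$. For the generations $k+1$ and $k-1$, the corresponding pairs are $(\lambda y_1,\lambda y_1+y_1)$ and $(\lambda y_1-y_1,y_1)$. Therefore, for $k$ of parity $e$,
\[\nabla u=\Gamma_e(y_1,\lambda y_1,y_2)\qquad\textrm{in }\hat Z_k,\]
where $\Gamma_e$ is smooth, $\mathbb Z^2$-periodic in its first two variables, and independent of $k$. In particular $\nabla u$ is bounded. Since $\Phi_c-x$, $v_c$ and $h_e$ tend to zero as $x_2\to0$, the map $u$ is Lipschitz on $\R^2$.

Condition \eqref{K1} holds because $\Div v=1$. In a disc of color $(e,i)$ we have $\bar\partial h_e=0$ and
\begin{equation}\label{decodeflat}
 \partial h_e=2\pi\ii\,\big(\exp(2\pi\ii y),\ \lambda\exp(2\pi\ii\lambda y)\big).
\end{equation}
This vector stays in a compact subset of $(\CC\setminus\{0\})^2$. The modulus of its first entry determines $y_2$, and the arguments of its entries determine $(y_1,\lambda y_1)$ modulo $\mathbb Z^2$, both in a smooth way. Composing with $\Gamma_e$ and cutting off, we obtain $G_e$, so that \eqref{K2} holds as well.

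Finally, suppose that $X\in K_+\cap K_-$. By \eqref{K1}, $P_c=0$ for some color $c=(e,i)$. Any point at which $\nabla u$ is close to $X$ then lies in a disc of color $c$. By \eqref{decodeflat}, approximating from the upper half-plane gives $|H_{e,1}^+|\le2\pi\exp(-\pi)$, while approximating from the lower half-plane gives $|H_{e,1}^+|\ge2\pi\exp(\pi)$. Hence $K_+$ and $K_-$ are disjoint, and Theorem~\ref{flat} is proven.

\end{document}
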